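\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\T}{\mathbf{T}}
\newcommand{\tri}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\sys}{\operatorname{sys}}

\begin{document}

\title[The Complexity of Cyclic Covers]{The Complexity of Cyclic Covers of \\ Fibered Hyperbolic 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\T(M)$ be the least number of tetrahedra in a triangulation of $M$, and let $M_n$ be the mapping torus of the $n$-th power of a pseudo-Anosov homeomorphism of a closed orientable surface. We prove that there are a rational number $\rho>0$ and a periodic sequence $\varepsilon_n$ such that
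\[
\T(M_n)=\rho n+\varepsilon_n
\]
for all large $n$, and that this formula can be computed from the monodromy. The reason is that every minimal triangulation of $M_n$ is cut, by fibers of bounded size, into blocks of bounded size. Earlier work determined $\T(M_n)$ up to a multiplicative constant.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{complexity} $\T(M)$ of a closed orientable 3-manifold $M$ is the least number of tetrahedra from which $M$ can be glued; triangulations may be pseudo-simplicial. For irreducible manifolds other than $S^3$, $\R P^3$ and $L(3,1)$, it equals Matveev's complexity \cite{Mat}. A single value can be found by enumeration. A formula valid on an infinite family requires a lower bound with no loss at all, and few such bounds are available.

Most of them go back to the work of Jaco, Rubinstein and Tillmann \cite{JRT09,JRT13} on the $\Z/2\Z$-Thurston norm $\|\cdot\|$. The following general form is due to Nakamura, and independently to Jaco, Rubinstein, Spreer and Tillmann.

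\begin{thmalpha}[\cite{Nak,JRST1}]
If $M$ is closed, orientable and prime, and $\{0,\varphi_1,\varphi_2,\varphi_3\}$ is a rank-2 subgroup of $H^1(M;\Z/2\Z)$, then $\T(M)\geqslant 2+\|\varphi_1\|+\|\varphi_2\|+\|\varphi_3\|$.
\end{thmalpha}

A bound of this kind determines the complexity when some triangulation happens to attain it. This occurs for families of lens spaces and Seifert fibered spaces \cite{JRT09,JRST1,HS} and, with ideal triangulations, for once-punctured torus bundles \cite{JRST2}. For families of closed hyperbolic manifolds, the literature gives estimates up to a multiplicative constant. These come from volume \cite{MPV} and from the following theorem of Lackenby and Purcell.

\begin{thmalpha}[\cite{LP}]
The complexity of the mapping torus of a pseudo-Anosov homeomorphism of a closed orientable surface is within a bounded ratio of its stable translation length in the mapping class group. The bound depends only on the genus and on the generating set.
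\end{thmalpha}

The purpose of this article is to obtain exact formulas for these manifolds, with no hypothesis on homology or on the monodromy. Throughout, $S$ is a closed orientable surface of genus at least two, $\phi\colon S\to S$ is an orientation-preserving pseudo-Anosov homeomorphism, and $M_n$ is the mapping torus of $\phi^n$. Thus $M_1$ is an arbitrary closed orientable fibered hyperbolic 3-manifold, and the $M_n$ are its cyclic covers along the fibration.

\begin{thm}\label{thm:formula}
There are a rational number $\rho>0$, a periodic sequence $\varepsilon_n$ and an integer $n_0$ such that
\[
\T(M_n)=\rho n+\varepsilon_n\qquad\text{for all } n\geqslant n_0.
\]
\end{thm}

\begin{thm}\label{thm:algorithm}
There is an algorithm which, given $\phi$, computes $\rho$, $\varepsilon_n$, $n_0$, and the values $\T(M_n)$ for $n<n_0$.
\end{thm}

So one finite computation determines the complexity of the whole family. By Agol's theorem \cite{Agol}, every closed hyperbolic 3-manifold has such a family among its finite covers. The algorithm is far from practical, and we do not evaluate $\rho$ in any example.

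We do not look for an invariant that attains the complexity. We show instead that the minimal triangulations themselves are described by a finite amount of data.

\begin{thm}\label{thm:thin}
There are constants $K$ and $b_0$, depending only on $\phi$, with the following property. For every $n$ and every minimal triangulation of $M_n$, there is a non-empty family of disjoint fibers, each crossing the dual graph at most $K$ times, such that each complementary region contains at most $b_0$ vertices of the dual graph. In particular, these dual graphs have bounded treewidth.
\end{thm}

Several tools are borrowed. The sweep by normal and almost normal fibers, with whole components of the parallelity bundle moved at once, follows Lackenby and Purcell \cite{LP}; parallelity bundles and the removal of boundary-parallel annuli come from \cite{Lac}. Cutting a spine along a normal surface is due to Matveev \cite{Mat}, and is closely related to the crushing of Jaco and Rubinstein \cite{JR}. Our height function is the balance time of Masur and Minsky \cite{MM}, and Lemma~\ref{lem:curves} is an estimate of the kind used in \cite{MM,Rafi}. The use of a finite automaton is in the spirit of Cannon \cite{Can}. The new points are a logarithmic estimate, which locates a small filling graph inside the given triangulation, and a way of turning that graph into a small fiber without changing the triangulation.

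\subsection*{Outline}
Background on skeleta, fibers and heights is collected in \S\ref{sec:prelim}. In \S\ref{sec:anchors} we show that any triangulation of linear size contains small graphs that fill a fiber; we call them \emph{anchors}. In \S\ref{sec:cuts} we show that, in a minimal triangulation, every anchor lies on a small fiber, and we prove Theorem~\ref{thm:thin}. Theorems~\ref{thm:formula} and~\ref{thm:algorithm} are proved in \S\ref{sec:formula}.

\section{Fibers in Triangulated Surface Bundles}\label{sec:prelim}

The letter $C$ denotes positive constants that depend only on $\phi$ and may change from line to line. A quantity is \emph{bounded in terms of} some parameters if it has a bound depending only on them and on $\phi$, and not on $n$ or on the triangulation.

\subsection{Triangulations and Skeleta}
A polyhedron is \emph{simple} if the link of each point is a circle, a theta graph, or the complete graph $K_4$. Points of the last kind are its \emph{vertices}. Points of the last two kinds form its \emph{singular graph}, and the components of the rest are its \emph{regions}. A \emph{skeleton} of a closed 3-manifold is a simple subpolyhedron whose complement is a union of open balls.

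The 2-complex dual to a triangulation is a skeleton with one vertex for each tetrahedron, and its singular graph is the dual graph. Conversely, a skeleton is dual to a triangulation if its regions are discs and its singular edges are arcs. Since $M_n$ is irreducible with infinite fundamental group, we have the following.

\begin{thmalpha}[{\cite[\S\S2.1--2.2]{Mat}, \cite[Thm.\,6.1]{JR}}]\label{thm:matveev}
Every skeleton of $M_n$ has at least $\T(M_n)$ vertices. Every minimal triangulation of $M_n$ has one vertex.
\end{thmalpha}

\subsection{Fibers and Filling Graphs}
Let $\Mt=S\times\R$ and $\tau(x,s)=(\phi(x),s+1)$, so that $M_n=\Mt/\langle\tau^n\rangle$. A \emph{fiber} is a surface in $\Mt$ or $M_n$ isotopic to a level surface. A subset is \emph{trivial} if all of its loops are null-homotopic in the ambient manifold. A compact trivial subsurface of a fiber lies in a union of disjoint discs.

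We use the following consequences of \cite{Wal} freely. Disjoint fibers cobound a product. Projection identifies a fiber in $\Mt$ with $S$ up to isotopy, so curves and graphs on it define isotopy classes in $S$, on which $\tau$ acts as $\phi$. If discs in a fiber are replaced by other discs and the result is embedded, then it is a fiber. Such a replacement changes the region below the fiber only by trivial sets. Hence, if it is applied to a family of disjoint fibers and they remain disjoint, their order is preserved.

A \emph{filling graph} is a connected graph in $S$ whose complementary components, or \emph{faces}, are discs. We write $i(\cdot,\cdot)$ for the least number of crossings of two curves or graphs under isotopy. For a filling graph $G$ and a number $N$, only finitely many isotopy classes of filling graphs $G'$ with at most $N$ edges satisfy $i(G,G')\leqslant N$.

\subsection{Heights of Curves}
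Give $S$ the singular flat metric in which $\phi$ multiplies horizontal lengths by $\lambda>1$ and vertical lengths by $\lambda^{-1}$. The horizontal and vertical foliations are minimal and have no saddle connections \cite{FLP}. A \emph{curve} is an isotopy class of essential simple closed curves. Each curve $a$ has a geodesic representative made of saddle connections; let $u(a)$ and $v(a)$ be its total horizontal and vertical lengths. The \emph{height} of $a$ is
\[
h(a):=\frac{\log\big(u(a)/v(a)\big)}{2\log\lambda},\qquad\text{so that}\qquad h(\phi a)=h(a)+1.
\]

\begin{lem}\label{lem:curves}
For all curves $a,b$ we have $|h(a)-h(b)|\leqslant C\log(2+i(a,b))$. Moreover, there is a constant $D_0$ such that curves with $|h(a)-h(b)|\geqslant 2D_0$ fill $S$; and, for each $N$, the pairs of such curves with $i(a,b)\leqslant N$ form finitely many $\phi$-orbits.
\end{lem}

\begin{proof}
By minimality and compactness there are $\ell,\delta>0$ with the following property: every straight segment of length $\ell$ within angle $\delta$ of the horizontal crosses, in its interior, every straight segment of length $\ell$ within angle $\delta$ of the vertical. Decrease $\delta$ so that no saddle connection of length at most $\ell$ is within angle $\delta$ of either direction.

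If $v(a)/u(a)$ is small enough, at least half of $u(a)$ comes from saddle connections within angle $\delta$ of the horizontal. These contain at least $u(a)/4\ell$ segments of length $\ell$. The same holds vertically for $b$ if $u(b)/v(b)$ is small enough. Transverse crossings of geodesics at regular points are essential, so $i(a,b)\geqslant u(a)v(b)/16\ell^2$.

Put $w=\sqrt{uv}$, which is $\phi$-invariant. If $h(a)-h(b)\geqslant D_0$ with $D_0$ large, a power of $\phi$ makes both ratios small. Therefore
\begin{equation}\label{eqn:height}
i(a,b)\geqslant \frac{w(a)\,w(b)}{16\ell^2}\,\lambda^{h(a)-h(b)}\qquad\text{whenever } h(a)-h(b)\geqslant D_0.
\end{equation}
Every curve has a translate with $|h|\leqslant 1/2$, whose flat length is at most $Cw$. So $w$ has a positive lower bound, and only finitely many orbits of curves have $w$ below a given value. The inequality and the finiteness statement now follow from \eqref{eqn:height}. If $|h(a)-h(b)|\geqslant2D_0$, then every curve differs in height by at least $D_0$ from $a$ or from $b$, and so meets it.
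\end{proof}

\subsection{Heights of Fibers}
Fix a triangulation of some $M_k$ and lift it to $\Mt$. Let $F\subset\Mt$ be a fiber in general position. The \emph{length} of a loop on $F$ that avoids the edges is its number of crossings with the faces. Let $\len(b)$ be the least length of a loop homotopic to $b$, and let $\sys(F)$ be the least length of an essential loop. The part of $F$ in the interior of a tetrahedron is trivial, so $\sys(F)\geqslant1$. A shortest essential loop may be taken simple. We choose one, and call its height the \emph{height} $h(F)$ of $F$.

\begin{lem}\label{lem:systole}
For every curve $b$ on $F$, we have $|h(b)-h(F)|\leqslant C\log\big(2+\len(b)/\sys(F)\big)$.
\end{lem}

\begin{proof}
Let $a$ be the chosen curve, and represent $a$ and $b$ by shortest loops in general position. Cut each loop at every $\lceil\sys(F)/2\rceil$-th crossing with a face. This cuts $a$ into at most $3$ arcs and $b$ into at most $3\len(b)/\sys(F)$ arcs, each with fewer than $\sys(F)/2$ crossings in its interior. In the universal cover of $F$, a lift of an arc of $a$ meets at most one lift of a given arc of $b$; otherwise we obtain an essential loop shorter than $\sys(F)$. Hence $i(a,b)\leqslant 9\len(b)/\sys(F)$, and Lemma~\ref{lem:curves} applies.
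\end{proof}

The next lemma says that a fiber makes little progress in height as long as a non-trivial part of it stays fixed.

\begin{lem}\label{lem:slow}
Let $F,F'$ be fibers in general position. Let $Z\subset F$ be a compact non-trivial subsurface whose boundary has total length at most $s$. Suppose that $Z\subset F'$, or that $Z$ can be moved into $F'$ by an isotopy in which each point stays in its open simplex. Then $|h(F)-h(F')|\leqslant C\log(2+s)$.
\end{lem}

\begin{proof}
We may assume $s\geqslant 1$. If a component of $\partial Z$ is essential, apply Lemma~\ref{lem:systole} to it on both fibers. Otherwise, we replace $Z$ by a component whose complement, in $F$ and in $F'$, consists of discs.

We claim that an essential loop of length $\ell$ on either fiber is homotopic to a loop in $Z$ of length at most $3s^2\ell$. Base the loop in $Z$ and lift it to a path in the universal cover of the fiber. Whenever the path enters a lift of a complementary disc, run along the boundary of that lift to the last exit point. Each detour has length at most $s$. The path consists of $\ell+1$ arcs that miss the faces, and each of them meets at most $s$ lifted boundaries of positive length. This proves the claim.

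Thus $\sys(F)\leqslant3s^2\sys(F')$, and the curve that defines $h(F)$ has length at most $9s^4\sys(F')$ on $F'$. Lemma~\ref{lem:systole} completes the proof.
\end{proof}

\subsection{Pieces and Parallelity}\label{ssec:pieces}
A closed surface in general position is \emph{standard} if it meets each face in arcs and each tetrahedron in discs. Here and in \S\ref{sec:anchors} we delete small open balls about the vertices, so that the vertex links are always among our surfaces. A \emph{product} then means $S\times I$ with finitely many balls removed.

Disjoint standard surfaces cut each tetrahedron into balls, called \emph{pieces}. The \emph{link} of a piece is a graph. It has a vertex for each polygon in which the piece meets a face, and an edge for each segment in which the piece meets an edge. A piece whose link is a circle is a \emph{prism}. If the surfaces consist of normal triangles, quadrilaterals and octagons, then each tetrahedron contains at most two pieces that are not prisms. Their links are $K_4$, a theta graph with five edges, or, next to an octagon, two triangles joined by a bridge.

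A region $W$ bounded by standard surfaces has a handle structure. Its 0-handles are the pieces, its 1-handles are the thickened polygons, and its 2-handles are the thickened segments. The prisms, the 1-handles given by rectangles, and all the 2-handles form an $I$-bundle whose $\partial I$-bundle lies in $\partial W$. This is the \emph{parallelity bundle} of $W$. The other handles form the \emph{guts}, which meet the parallelity bundle in vertical annuli.

An \emph{almost normal} surface is normal except for one exceptional part in one tetrahedron. That part is an octagon, or two normal discs joined by a tube parallel to an edge. We use the following theorem of Rubinstein and Stocking; see also \cite{LP} for its use with fibers.

\begin{thmalpha}[\cite{Rub,Sto}]\label{thm:almost}
Suppose that two disjoint normal fibers in a triangulation of $M_k$ cobound a product region that is not a union of prisms. Then this region contains an almost normal fiber.
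\end{thmalpha}

\section{Anchors in Triangulations of Linear Size}\label{sec:anchors}

Minimality plays no role in this section. We look for graphs of the following kind.

\begin{defn}
An \emph{$N$-anchor} in a triangulation of $M_k$ is a graph $\Gamma$ that misses the edges and lies on a fiber $F$, with $F-\Gamma$ an open disc, subject to the following condition. The tetrahedra and faces that meet $\Gamma$ can be subdivided, into at most $N$ tetrahedra in all and leaving the other simplices unchanged, so that $\Gamma$, a regular neighborhood $V$ of $\Gamma$, and the regular neighborhood $F\cap V$ of $\Gamma$ in $F$ become subcomplexes.
\end{defn}

\begin{prop}\label{prop:anchor}
For each $\kappa>0$ there are a number $N$, a finite set $\A_*$ of filling graphs, and a function $\Delta_0$ with the following property. Let $X$ be a product region between two normal fibers in a triangulation of $M_k$. Lift $X$ to $\Mt$, let $h_0<h_1$ be the heights of its ends, and put $\Delta=h_1-h_0$. Suppose that $X$ meets at most $\kappa\Delta$ tetrahedra, and that at most $b$ of them are declared forbidden. If $\Delta\geqslant\Delta_0(b)$, then $X$ contains an $N$-anchor $\Gamma$, on a fiber in $X$, that misses the forbidden tetrahedra and satisfies $\Gamma\in\phi^j\A_*$ for an integer $j$ with
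\[
h_0+\Delta/4\leqslant j\leqslant h_1-\Delta/4.
\]
\end{prop}

The argument has two parts. First we cut $X$ into slices whose total weight is linear in the number of tetrahedra. Then we group the slices into windows of a fixed large weight $L$. A window either contains an anchor or gains only $C\log L$ in height. The total gain in height is linear, so not every window can be of the second kind.

\subsection{Slices}

\begin{lem}\label{lem:slices}
There are disjoint standard fibers $F_0,\dots,F_m$, running in order from one end of $X$ to the other, some normal spheres disjoint from them, and integers $w_i(\sigma)\geqslant0$ for $1\leqslant i\leqslant m$ and each tetrahedron $\sigma$ that meets $X$, with the following properties. Write $W_i$ for the \emph{slice} between $F_{i-1}$ and $F_i$, and $w_i=\sum_\sigma w_i(\sigma)$ for its \emph{weight}.
\begin{enumerate}
\item $\sum_i w_i(\sigma)\leqslant14$ for each $\sigma$.
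\item Each disc of these surfaces has at most $14$ sides. They cut $W_i\cap\sigma$ into prisms and at most $Cw_i(\sigma)$ other pieces, each bounded by at most $C$ discs.
\item $|h(F_{i-1})-h(F_i)|\leqslant C\log(2+w_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a maximal family of disjoint normal fibers in $X$ that includes its ends and has no two members normally parallel. It is finite, because each region between consecutive members contains a piece that is not a prism. Let $Y$ be such a region, with ends $F$ and $F'$. Every normal fiber in $Y$ is normally parallel to $F$ or to $F'$. By Theorem~\ref{thm:almost}, $Y$ contains an almost normal fiber $A$. We fill $Y$ with slices by normalizing $A$. Slices between normally parallel fibers get weight zero, and satisfy (3) by Lemma~\ref{lem:slow}.

If $A$ has an octagon, we put $A$ in our sequence and treat its two sides in the same way; let $Z_0$ be the region between $A$ and $F'$. If $A$ has a tube, compressing the tube gives a normal fiber $A_0$ and a normal sphere $\Sigma$, joined by a segment $e_0$ of an edge. We may assume that $A_0$ is normally parallel to $F$. Then $\Sigma$ lies between $A_0$ and $F'$. We put $A_0$ in our sequence, and let $Z_0$ be the region bounded by $A_0$, $\Sigma$ and $F'$. The pieces cut out by all the normal and octagonal surfaces chosen so far, for all $Y$, are called \emph{original}.

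For a set $E$ of 2-handles of $Z_0$, let $Z(E)\subset Z_0$ consist of these 2-handles, the 1-handles that they meet, and, in each original piece, one ball for each component of the subgraph of its link spanned by $E$. The boundary of $Z(E)$ is standard. We start with all the 2-handles and shrink $E$ in stages. After each stage, $Z(E)$ will be a product with one end $F'$ and another end $F_E$. Also, each component of the parallelity bundle of $Z_0$ will either lie in $Z(E)$ or have no 2-handle in $E$.

\emph{One stage.} Suppose that $e\in E$ is a bridge in one of the subgraphs. Then the corresponding 0-handle contains a disc $\delta$ whose boundary runs once along $e$ and otherwise lies in $\partial Z(E)$. The disc of $\partial Z(E)$ met by $\delta$ crosses an edge twice, so it belongs to $F_E$. Removing $e$ and a neighborhood of $\delta$ is an isotopy of $F_E$. In the tube case, the first stage instead uses $e=e_0$, with $\delta$ empty; removing $e_0$ joins $\Sigma$ to $A_0$ and leaves a product.

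Next remove the rest of the component $J$ of the parallelity bundle of $Z_0$ that contains $e$. Following a spanning tree, each 2-handle of $J$ can be removed together with a rectangle by an isotopy. Removing the remaining rectangles cuts along discs, and the prisms of $J$ are then isolated. The boundary of a product is incompressible, so each cut only splits off a punctured ball, which we discard. Let $F^1$ be the resulting end.

Finally, cut along discs that miss the faces, so as to remove the 1-handles that meet no 2-handle and to split the 0-handles with disconnected link. Discard punctured balls again. What remains is $Z(E')$ for a smaller set $E'$. Push $F_{E'}$ slightly into it, and add $F_{E'}$ to the sequence.

\emph{Weights.} For the new slice, let $w_i(\sigma)$ count the original pieces in $\sigma$ that are not prisms and lose a 2-handle at this stage. In the first stage of the tube case, also count the original pieces inside $\Sigma$ that are not prisms. Each $\sigma$ has at most two original pieces that are not prisms, and their links have at most seven edges. This gives (1). An original piece that loses no 2-handle meets the slice in thin collars, which are prisms. An original prism is either untouched or removed entirely. The remaining parts of the slice are determined by pairs of subgraphs of the links in \S\ref{ssec:pieces}. This gives (2).

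The part of $F^1$ not contained in $F_E$ lies in the frontier of $J$ and of the neighborhood of $\delta$. It consists of disjoint discs and annuli, with boundary of total length at most $Cw_i$. So $F^1\cap F_E$ is non-trivial. In the first stage of the tube case, $F^1$ also contains parts of $\Sigma$. But then $J$ is a product over a subsurface of $\Sigma$, hence trivial, and $F^1\cap A_0$ is again non-trivial. In both cases Lemma~\ref{lem:slow} applies to the old end and $F^1$. It also applies to $F^1$ and $F_{E'}$, which differ in discs with boundary of length zero. This gives (3).

\emph{Termination.} The process stops when no bridge remains. Each face of a connected bridgeless subgraph of a link of $Z_0$ is then bounded by a cycle of length $3$ or $4$. So the last $F_E$ is normal. The region between $F$ and $F_E$ contains the octagon or the sphere $\Sigma$, so it is not a union of prisms between normal discs. Hence $F_E$ is normally parallel to $F'$, and $Y$ has been filled.
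\end{proof}

\subsection{Windows}
A \emph{window} is a union of consecutive slices. Its weight is the sum of their weights, and its \emph{progress} is the absolute difference of the heights of its ends.

\begin{lem}\label{lem:window}
There is a constant $C_1$, depending only on $\phi$, such that for each $L$ there are numbers $N$, $f(L)$ and a finite set $\A_*$ with the following property. Let $W$ be a window with ends $F,F'$, weight at most $L$, and progress greater than $C_1\log(2+L)$. Then its progress is at most $f(L)$, and a fiber in $W$ carries an $N$-anchor $\Gamma\in\phi^{\lfloor h(F)\rfloor}\A_*$ that meets only tetrahedra in which $W$ has positive weight.
\end{lem}

\begin{proof}
Give $W$ the handle structure determined by $\partial W$ alone, with parallelity bundle $B$ and guts $U$. A piece of $W$ that is a union of prisms is a prism. By Lemma~\ref{lem:slices}(2), $U$ lies in tetrahedra of positive weight, its pieces are bounded by at most $CL$ discs in all, and the boundary of $B\cap\partial W$ has length at most $CL$.

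If a non-trivial component of $B$ joins $F$ to $F'$, then Lemma~\ref{lem:slow} bounds the progress by $C\log(2+L)$. We take $C_1$ large enough to exclude this.

Consider any other component $J$ of $B$. Since $S\times I$ contains no properly embedded M\"obius band, $J=R\times I$. If $J$ is trivial, then $R$ is planar. If not, $J$ meets no vertex link, so $R\times\partial I$ lies in one end, say $F$. Then $R\times\{0\}$ and $R\times\{1\}$ are disjoint and homotopic in $F$. Any two loops in $R$ therefore have intersection number zero, so these subsurfaces are parallel annuli with discs removed. Thus $R$ is planar, and $J$ has exactly two essential vertical annuli. With the vertex balls restored, each of them cuts off a solid torus. Since the annuli are disjoint, the solid tori are nested, and the larger one contains $J$.

Isotope $F$ across the outermost such solid tori that meet it, and slightly further into $W$. The resulting fiber meets only trivial components of $B$. Hence its intersection with $U$ contains a graph $\Gamma$ whose complement in that fiber is a disc. Also, $B$ meets $F$ and $F'$ inside disjoint discs and annuli. So there are essential simple closed curves $a\subset F\cap U$ and $a'\subset F'\cap U$, of length at most $CL$.

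For given $L$, the discs that bound the pieces of $U$ can be arranged in their tetrahedra in only finitely many ways. Moreover, $W$ is recovered from $U$ by attaching products over planar surfaces along boundedly many annuli. So there are finitely many possibilities, up to homeomorphism, for the pair $(W,U)$ together with the position of $U$ in the tetrahedra that it meets. For each possibility, fix $a$, $a'$ and $\Gamma$ once and for all. Then $\Gamma$ is an $N$-anchor with $N$ bounded in terms of $L$. The triple $(a,a',\Gamma)$, projected to $S$, has finitely many types up to homeomorphism of $S$. In particular $i(a,a')$ is bounded in terms of $L$, and so is the progress, by Lemmas~\ref{lem:curves} and~\ref{lem:systole}.

By Lemma~\ref{lem:systole}, the heights of $a$ and $a'$ are within $C\log(2+L)$ of $h(F)$ and $h(F')$. If $C_1$ is large enough, it follows that $|h(a)-h(a')|\geqslant2D_0$. By Lemma~\ref{lem:curves}, the pair $\phi^{-\lfloor h(F)\rfloor}(a,a')$ fills $S$ and belongs to a finite set. A filling pair has finite stabilizer in the mapping class group. Hence $\phi^{-\lfloor h(F)\rfloor}\Gamma$ also belongs to a finite set $\A_*$.
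\end{proof}

\subsection{Counting}
We now prove Proposition~\ref{prop:anchor}. The total weight $w$ of the slices is at most $14\kappa\Delta$. Group them greedily into windows, so that each window either has weight at most $L$ or is a single slice, and any two consecutive windows together have weight greater than $L$. There are at most $2w/L+1$ windows. If $s$ denotes the weight of a window, then $\sum\max(s,L)\leqslant3w+L$.

Call a window \emph{fast} if it satisfies the hypotheses of Lemma~\ref{lem:window}, and \emph{slow} otherwise. By that definition and Lemma~\ref{lem:slices}(3), a slow window has progress at most $C\log(2+\max(s,L))$. Since $\log(2+x)/x$ is decreasing, the total progress of the slow windows is at most
\[
C\,\frac{\log(2+L)}{L}\,(42\kappa\Delta+L).
\]
Fix $L$, depending only on $\kappa$ and $\phi$, so that this is at most $\Delta/8+C\log(2+L)$. This determines $N$ and $\A_*$.

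At most $14b$ windows have positive weight in a forbidden tetrahedron, and the fast ones among them have total progress at most $14bf(L)$. The heights of the ends of the windows must cross the interval $[h_0+\Delta/3,\,h_1-\Delta/3]$. For $\Delta$ large in terms of $b$, the windows considered so far cannot account for this. So some fast window with no weight in forbidden tetrahedra has its heights within $f(L)$ of that interval. Its anchor has the required properties. This proves Proposition~\ref{prop:anchor}.

\section{Cuts in Minimal Triangulations}\label{sec:cuts}

In this section we prove Theorem~\ref{thm:thin}. Let $\tri$ be a minimal triangulation of $M_n$, with dual skeleton $P$. By Theorem~\ref{thm:matveev}, $M_n-P$ is a single ball.

Again there are two parts. First we show that an anchor extends to a fiber of bounded size. The complement of the anchor in its fiber is a disc, and if this disc met many tetrahedra in quadrilaterals, then cutting along it would produce a smaller skeleton. Then we take an extremal family of such fibers, and show that any long gap in it could be split by a further one.

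\subsection{Cuts}
A \emph{cut} is a fiber $F$ in general position with respect to $P$. Its \emph{size} $|F|$ is the number of points in which it meets the singular graph. Since $F-P$ is trivial, exactly one component of $F\cap P$ is a filling graph. We call it the \emph{core} $G(F)$. It is trivalent, with at most $|F|$ vertices.

A cut is \emph{clean} if $F\cap P=G(F)$. Any family of disjoint cuts can be made clean without changing the cores or increasing the sizes. To do this, keep a neighborhood of each core, and cap off its boundary circles by disjoint discs in the ball $M_n-P$. A family of clean cuts divides the regions of $P$ into discs, and divides $M_n-P$ into balls. By an isotopy preserving $P$, it can be pushed arbitrarily close to the union of the closed faces of $\tri$ dual to the singular edges that it crosses. We call these the \emph{crossed faces}.

Fix a trivalent filling graph $\gamma$ transverse to $\phi(\gamma)$. For integers $j<j'$, the \emph{standard polyhedron} in $S\times[j,j']$ is the union of the levels $S\times\{k\}$ for $j\leqslant k\leqslant j'$ and the walls $\phi^k(\gamma)\times[k,k+1]$ for $j\leqslant k<j'$. Its complementary components are balls, and each interior level carries the same number $C_0$ of vertices. Closing it up gives $\T(M_n)\leqslant C_0n$.

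\begin{lem}\label{lem:efficient}
Let $\A$ be a finite set of filling graphs. Let $F,F'\subset\Mt$ be consecutive members of a $\tau^n$-invariant family of disjoint clean cuts, with $G(F)\in\phi^j\A$, $G(F')\in\phi^{j'}\A$ and $j<j'$, where $j'=j+n$ if $F'=\tau^nF$. Then the region $X$ between them contains at most $C_0(j'-j)+c(\A)$ vertices of $P$, where $c(\A)$ is bounded in terms of $\A$.
\end{lem}

\begin{proof}
If $F'=\tau^nF$, use $\T(M_n)\leqslant C_0n$. Otherwise, replace $P\cap X$ in $M_n$ by the standard polyhedron, including its end levels. The first and last walls can be placed so that their crossings with the two cores are bounded in terms of $\A$. The result is a skeleton of $M_n$, and Theorem~\ref{thm:matveev} gives the inequality.
\end{proof}

\subsection{Crushing}

\begin{prop}\label{prop:crush}
For each $N$ there is a number $K$ with the following property. After an isotopy preserving each simplex, every $N$-anchor $\Gamma$ in $\tri$ lies on a cut $F$ such that
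\[
|F|\leqslant K,\qquad |F\cap P\cap\tri^{(2)}|\leqslant K,\qquad |\Gamma\cap P|\leqslant K.
\]
\end{prop}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $N$. Let $F_0$ be a fiber, and $V$ a neighborhood, as in the definition of an anchor. The exterior $Q$ of $V$ is triangulated by at most $\T(M_n)+N$ tetrahedra, and $\partial Q$ has a bounded number of triangles. Let $c$ be the boundary of the disc $D_*=F_0\cap Q$.

\emph{A normal disc.} Cutting $Q$ along $D_*$ gives $S\times I$, with the two copies of $D_*$ on different boundary components. The boundary of $S\times I$ is incompressible, so an outermost arc argument shows that $D_*$ is the only essential disc in $Q$ up to isotopy. Normalization turns an essential disc into an essential normal disc without lengthening its boundary. Hence $D_*$ is isotopic to a normal disc $D$ with boundary of bounded length. Let $q$ be the number of tetrahedra that contain a quadrilateral of $D$.

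\emph{The number $q$ is bounded.} Cut the tetrahedra of $Q$ along $D$ and the vertex links. In each piece outside the vertex neighborhoods, take the cone on its link. These cones fit together to form a simple polyhedron $P'$, with boundary on $\partial Q$. It has one vertex in each tetrahedron without quadrilaterals, and none in the others. The graph $P'\cap\partial Q$ has a bounded number of vertices and edges. The components of $Q-P'$ are neighborhoods of the vertices and a neighborhood $D\times(-1,1)$ of $D$.

Add to $P'$ the surface $\partial V$ and a system of discs that cuts the handlebody $V$ into a ball. The discs can be chosen so that their boundaries cross $P'$ a bounded number of times. The result is a skeleton of $M_n$. It has at most $\T(M_n)+N-q+c'$ vertices, with $c'$ bounded. By Theorem~\ref{thm:matveev}, $q\leqslant N+c'$.

\emph{A bounded disc.} Let $Y$ be the subcomplex of $\tri$ generated by the tetrahedra that were subdivided or contain a quadrilateral of $D$. It has a bounded number of simplices. In every other tetrahedron, $D$ consists of triangles. Push these toward the corners. Then $D$ misses the cells of $P$ dual to simplices outside $Y$, so it lies in a regular neighborhood $\nu(Y)$. Thus $c$ bounds a disc in $\nu(Y)\cap Q$.

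The manifold $\nu(Y)$ is built from one handle for each simplex of $Y$, and it contains the subdivided tetrahedra. So there are finitely many possibilities, up to homeomorphism respecting the simplices, for $\nu(Y)$ together with $V$, $F_0\cap V$ and $\Gamma$. For each possibility, fix a general position for $P\cap\nu(Y)$. If $c$ bounds a disc in $\nu(Y)\cap Q$, also fix one such disc $D'$ in general position. Then $F=(F_0\cap V)\cup D'$ is a fiber that contains $\Gamma$, and the three quantities in the statement are bounded.
\end{proof}

\subsection{Swapping}
The cut just constructed may cross cuts found earlier. We can remove these intersections unless an earlier cut can be made smaller.

\begin{lem}\label{lem:swap}
For each $K$ there is a number $K'$ with the following property. Let $\F$ be a family of disjoint clean cuts in $M_n$, each of size at most $K$. Let $\Gamma\subset F$ be as in Proposition~\ref{prop:crush}, and suppose that $\Gamma$ misses the crossed faces of $\F$. Push $\F$ close to its crossed faces. Then one of the following holds.
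\begin{enumerate}
\item $\Gamma$ lies on a cut of size at most $K$ that is disjoint from $\F$.
\item Replacing one disc in some $F_1\in\F$ gives a cut $F_2$, disjoint from the other members, with $|F_2|<|F_1|$ and $i(G(F_1),G(F_2))\leqslant K'$.
\end{enumerate}
\end{lem}

\begin{proof}
For $F_1\in\F$, the graph $F_1\cap P$ runs at most $K$ times along each edge of the graph $P\cap\tri^{(2)}$. So we may assume $|F\cap F_1\cap P|\leqslant K^2$. Each circle of intersection of $F$ with $\F$ misses $\Gamma$. It therefore bounds a disc in $F-\Gamma$, and also a disc in a member of $\F$. Among all these discs, consider those that meet the singular graph least often.

Suppose one of them lies in a member of $\F$. Choose it innermost, so that its interior misses $F$. Replace the disc of $F$ with the same boundary by a parallel copy of it. This keeps $\Gamma$ on $F$, does not increase $|F|$, removes a circle of intersection, and creates no new intersections. If we can repeat this until no circle remains, we obtain (1).

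Otherwise we reach a stage at which all the least discs lie in $F$. Choose an innermost one, $D$. Its interior misses $\F$, and the disc $D_1\subset F_1\in\F$ with the same boundary meets the singular graph strictly more often. Put $F_2=(F_1-D_1)\cup D$. The circle $\partial D_1$ meets $P$ at most $K^2$ times. So a copy of $G(F_1)$ can be pushed out of $D_1$, into a collar of $\partial D_1$, in such a way that its number of crossings with $P$ is bounded in terms of $K$. This copy lies on $F_2$, which gives (2).
\end{proof}

\subsection{Closing the Gaps}\label{ssec:gaps}
Take $\kappa=2C_0$ in Proposition~\ref{prop:anchor}. This gives $N$ and $\A_*$, and then $K$ and $K'$. Let $\A_0$ be the set of trivalent filling graphs with at most $K$ vertices that cross some member of $\A_*$ at most $K$ times. Let $\A_{r+1}$ consist of $\A_r$ and the trivalent filling graphs with at most $K$ vertices that cross some member of $\A_r$ at most $K'$ times. These sets are finite up to isotopy. Put $\A=\A_K$.

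\begin{defn}
A \emph{system} is a $\tau^n$-invariant family of disjoint cuts $F_i\subset\Mt$, indexed by $i\in\Z$ in increasing order, with strictly increasing integer \emph{labels} $j_i$. We require that $\tau^n$ raises labels by $n$, and that
\[
|F_i|\leqslant K,\qquad G(F_i)\in\phi^{j_i}\A_{K-|F_i|}.
\]
Its \emph{score} is the sum of $K+1-|F_i|$ over one period.
\end{defn}

\begin{prop}\label{prop:system}
There are constants $p_0$ and $b_0$, depending only on $\phi$, such that for all large $n$, every minimal triangulation of $M_n$ has a system of clean cuts with $j_{i+1}-j_i\leqslant p_0$ and with at most $b_0$ vertices of $P$ between consecutive cuts.
\end{prop}

\begin{proof}
We first show that a system exists. A fiber is incompressible, so it can be normalized in $\tri$. Let $X$ be the complement of a thin collar of a normal fiber. It meets at most $C_0n$ tetrahedra, and the heights of its ends differ by at least $n-C$. For large $n$, Propositions~\ref{prop:anchor} and~\ref{prop:crush} give a cut of size at most $K$ with a lift whose core lies in $\phi^j\A_0$. Its lifts form a system.

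A system has at most $n$ cuts in each period, so there is a system of maximal score. Cleaning does not lower the score, so we may take it clean. Let $F,F'$ be consecutive cuts, with labels $j<j'$, and let $X$ be the region between them. By Lemma~\ref{lem:efficient}, it suffices to bound $j'-j$.

To apply Proposition~\ref{prop:anchor}, we make the ends of $X$ normal. Regard $X$ as a subset of $M_{2n}$, and add $F$ and $F'$ to the lift of $P$. Shift the part outside $X$ by a small isotopy along $F\cup F'$, so that each core crosses its shifted copy transversely, at least once and at most $CK$ times. This gives a skeleton $P^*$ that is dual to a triangulation $\tri^*$. The vertices of $P^*$ in $X$ are those of $P$, together with at most $CK$ new ones. Declare the tetrahedra dual to the new ones forbidden.

The set $P^*\cap X$ is a simple subpolyhedron, so the boundary of its regular neighborhood is normal in $\tri^*$. The two outer boundary components bound a product $X^+$, namely $X$ with collars attached. It meets only the tetrahedra dual to vertices in $X$. By Lemma~\ref{lem:efficient}, their number is at most $C_0(j'-j)+c(\A)+CK$. An essential cycle in either core has length at most $CK$ on the corresponding end of $X^+$. By Lemma~\ref{lem:systole}, the heights of these ends are within a bounded distance of $j$ and $j'$.

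Suppose that $j'-j$ exceeds a sufficiently large constant $p_0$. Then Proposition~\ref{prop:anchor} gives an $N$-anchor $\Gamma\in\phi^k\A_*$, with $j<k<j'$, that misses the forbidden tetrahedra. So $\Gamma$ lies in a neighborhood of the vertices of $P$ in $X$ and of the singular edges contained in $X$. In that neighborhood $P^*$ and $P$ agree. Shrinking the collars, we may assume that the fiber carrying $\Gamma$ lies in the interior of $X$. Hence $\Gamma$ projects to an $N$-anchor in $\tri$ that misses the crossed faces of the system.

Apply Proposition~\ref{prop:crush} and Lemma~\ref{lem:swap}. In case (1) of that lemma, we obtain a cut between $F$ and $F'$, of size at most $K$, with core in $\phi^k\A_0$. Add it and its translates to the system, with label $k$ and its translates. In case (2), one cut in each period becomes smaller, and its core moves from $\phi^{j_i}\A_r$ into $\phi^{j_i}\A_{r+1}$. In both cases we obtain a system of larger score, which is a contradiction.
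\end{proof}

Only finitely many minimal triangulations occur for the remaining values of $n$, and they are covered by enlarging the constants. Ordering the vertices of the dual graph region by region bounds its cutwidth, and hence its treewidth. This proves Theorem~\ref{thm:thin}.

\section{The Exact Formula}\label{sec:formula}

By Proposition~\ref{prop:system}, a minimal triangulation of $M_n$ is a cyclic word in finitely many blocks. We now show that the words which give skeleta are recognized by a finite automaton.

\subsection{Blocks}
Fix a representative of each class in $\A$. For $G,G'\in\A$ and $1\leqslant p\leqslant p_0$, a \emph{block} of type $(G,G',p)$ is a simple polyhedron with boundary in $S\times[0,1]$, such that:
\begin{itemize}
\item its boundary is $(G\times\{0\})\cup(\phi^p(G')\times\{1\})$;
\item it has at most $b_0$ vertices, its singular edges are arcs, and its regions are discs;
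\item it cuts $S\times[0,1]$ into balls.
\end{itemize}
The \emph{record} of a block consists of its type, its number $b$ of vertices, and the partition of the faces of $G$ and $G'$ according to the ball that they lie on. There are finitely many records.

Take blocks of types $(G_{i-1},G_i,p_i)$ for $1\leqslant i\leqslant m$, with $G_m=G_0$, and put $n=\sum p_i$. Apply $\phi^{p_1+\dots+p_{i-1}}$ to the $i$-th block and stack them. The top graph is $\phi^n(G_0)$, so the stack closes up to a simple polyhedron in $M_n$ with $\sum b_i$ vertices. Its complement is made of balls glued along the faces of the graphs. So it is a skeleton exactly when the incidence graph of these balls and faces is a forest. In that case we call the sequence of records \emph{admissible}.

Let $\Omega\subset\mathbb{N}^2$ be the set of pairs $(\sum p_i,\sum b_i)$ that arise from admissible sequences. Theorem~\ref{thm:matveev} shows that $b\geqslant\T(M_n)$ whenever $(n,b)\in\Omega$. Conversely, take a system as in Proposition~\ref{prop:system}. Choose product structures on the regions between its cuts, $\tau^n$-equivariantly and compatibly with the projection to $S$, so that the cores are exactly the translates of our representatives. This exhibits $P$ as an admissible stack. Therefore
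\begin{equation}\label{eqn:min}
\T(M_n)=\min\{b\mid(n,b)\in\Omega\}\qquad\text{for all large }n.
\end{equation}

\subsection{Periodicity}
Admissibility is decided by a finite automaton that reads the records in order. It remembers the first graph $G_0$, the current graph $G_i$, and the partition of the faces of these two graphs given by the components of the incidence graph so far. It rejects if the types do not match, or if a new block creates a cycle. It accepts if the last graph is $G_0$ and identifying the two sets of faces creates no cycle.

By Parikh's theorem \cite{Par}, $\Omega$ is semilinear, that is, a finite union of translates of finitely generated submonoids of $\mathbb N^2$. Semilinear sets are exactly the sets definable in Presburger arithmetic \cite{GS}. So the graph of the function on the right of \eqref{eqn:min} is semilinear as well. Hence there is an integer $p$ such that, for large $n$, $\T(M_n)$ agrees with an affine function with rational coefficients on each residue class modulo $p$.

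It remains to compare the slopes. In a minimal stack for $M_n$, replace one block of type $(G,G',p_i)$ by the standard polyhedron of length $p_i+1$, as in Lemma~\ref{lem:efficient}. This gives a skeleton of $M_{n+1}$, so $\T(M_{n+1})\leqslant\T(M_n)+C$ for large $n$. Thus the slope on each residue class is at most the slope on the preceding one, and all the slopes have a common value $\rho$. Finally, $\T(M_n)$ is at least the simplicial volume of $M_n$, which is $n$ times that of the hyperbolic manifold $M_1$. So $\rho>0$. This proves Theorem~\ref{thm:formula}.

\subsection{Effectivity}
We finish with Theorem~\ref{thm:algorithm}. The passage from the automaton to the formula is effective \cite{Par,GS}. Each single value $\T(M_n)$ is computable, by listing triangulations and solving the homeomorphism problem for Haken manifolds \cite[Ch.\,6]{Mat}. So it suffices to compute the records and the threshold for $n$ in Proposition~\ref{prop:system}. All the constants in the proof are given by explicit estimates in terms of those obtained at the following four places.

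\begin{enumerate}
\item \emph{Lemma~\ref{lem:curves}.} The flat surface can be computed from $\phi$, with algebraic coordinates \cite{BH}. For rational $\ell$ and $\tan\delta$, the two properties required of $\ell$ and $\delta$ are first-order statements over the real numbers, so they are decidable. A search finds suitable values. The finite sets of orbits are found by listing closed geodesics of bounded flat length.
\item \emph{Lemma~\ref{lem:window}.} List all ways of forming guts of the allowed size and attaching products over planar surfaces. Decide which results are punctured copies of $S\times I$ \cite[Ch.\,6]{Mat}, and find a product structure on each by search. Discard those in which a non-trivial component of the bundle joins the two ends. For the others, the proof shows that $a$, $a'$, $\Gamma$ and a suitable subdivision exist, so a search finds them. This gives $N$, $f(L)$ and $\A_*$.
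\item \emph{Proposition~\ref{prop:crush}.} List the subdivisions with at most $N$ tetrahedra. Those in which $V$ is a regular neighborhood of $\Gamma$ can be recognized, and meridian discs can be found, by normal surface theory \cite[Ch.\,4]{Mat}. This bounds $q$. Then list the possibilities for $\nu(Y)$. Normal surface theory also decides whether $c$ bounds a disc in $\nu(Y)\cap Q$, and a search finds such a disc when there is one. This gives $K$.
\item \emph{Graphs and blocks.} The sets $\A_r$ are found by listing graphs with boundedly many crossings with a given filling graph. A block is determined by its polyhedron and a thickening, and these range over a finite list. For each, decide whether filling in the balls gives $S\times I$. If so, find a product structure, and compare the two boundary graphs with the pairs $(G,\phi^p(G'))$ up to a simultaneous homeomorphism of $S$. This gives the records.
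\end{enumerate}
This proves Theorem~\ref{thm:algorithm}.

\end{document}
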